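\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\sG}{{\mathsf G}}
\newcommand{\sV}{{\mathsf V}}
\newcommand{\sg}{{\mathsf g}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\End}{\operatorname{End}}
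\newcommand{\pr}{\operatorname{pr}}

\title[Finiteness and homogeneity for visible representations]{Howe's finiteness theorem and homogeneity for visible representations of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Howe's finiteness theorem for invariant distributions on any representation of a reductive $p$-adic group whose nullcone has finitely many geometric orbits. We also prove its sharp form, the homogeneity theorem, for such representations of split groups in large residue characteristic, and for adjoint representations in very good residue characteristic. The last case gives the Hales--Moy--Prasad conjecture on the range of the local character expansion for these primes, in particular for all symplectic and orthogonal groups with $p$ odd.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field of residue characteristic $p$, let $G$ be a connected reductive group over $F$, and let $V$ be an algebraic representation of $G$. For a closed $G(F)$-stable subset $\Omega\subset V$ we denote by $J(\Omega)$ the space of invariant distributions supported on $\Omega$. We denote by $\cN\subset V$ the set of vectors whose $G(F)$-orbit has $0$ in its closure.

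Suppose first that $V=\fg$ is the adjoint representation and that $F$ has characteristic zero. Howe's finiteness theorem says that if $\Omega$ is compact modulo conjugation and $L$ is a lattice, then $J(\Omega)$ has finite-dimensional restriction to $C_c(V/L)$. It was conjectured in general, and proved for $\mathrm{GL}_n$, by Howe \cite{Ho}. Harish-Chandra \cite{HC} proved it for all $G$ and derived from it the local character expansion. Rader and Rallis \cite{RR} extended it to tangent spaces of symmetric spaces. These proofs use the structure theory of nilpotent elements in a Lie algebra, which has no counterpart for a general $V$. Our first goal is to remove this dependence.

Following Kac \cite{Kac}, call $V$ {\it visible} if its nullcone has finitely many orbits over the algebraic closure. This class contains the representations attached to graded Lie algebras \cite{V} and all representations with finitely many orbits. It also contains the representations $\mathfrak{gl}_n\oplus F^n$ of $\mathrm{GL}_n$ and $\bigwedge^2F^{2n}\oplus F^{2n}$ of $\mathrm{Sp}_{2n}$ (see \cite{AH}, \cite{Kat}).

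\bigskip

\noindent
{\bf Theorem A}. {\it Let $F$ have characteristic zero and let $V$ be visible. Let $\Omega\subset V$ be a closed $G(F)$-stable subset on which every invariant polynomial is bounded. Then for every lattice $L\subset V$ the restriction of $J(\Omega)$ to $C_c(V/L)$ is finite-dimensional. If $L$ is large enough, this restriction is contained in that of $J(\cN)$.}

\bigskip

For applications one needs to know how large $L$ has to be. We answer this question in the following two settings.

\begin{itemize}
\item[(a)] The group $G$ is split, the pair $(G,V)$ is defined over $\Z$, the representation $V_\C$ is visible, and $p$ exceeds a constant depending only on $(G,V)$.
\item[(b)] The group $G$ is absolutely almost simple and $V=\fg$. The prime $p$ is very good for $G$, and it does not divide the order of the group of diagram automorphisms through which the Galois group acts.
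\end{itemize}

Here {\it very good} means that $p\nmid n$ in type $A_{n-1}$, that $p>2$ in types $B$, $C$, $D$, that $p>3$ in types $G_2$, $F_4$, $E_6$, $E_7$, and that $p>5$ in type $E_8$. In both settings $F$ may have positive characteristic.

Let $V_{x,r}\supset V_{x,r+}$ be the Moy--Prasad lattices attached to a point $x$ of the building and to $r\in\R$ (see Sec.\ \ref{MP-sec}). Put
$$V_{r+}=\bigcup_x V_{x,r+},\qquad \cD_{r+}=\sum_x C_c(V/V_{x,r+}),$$
and define $V_r$ and $\cD_r$ in the same way from the lattices $V_{x,r}$.

\bigskip

\noindent
{\bf Theorem B}. {\it Assume (a) or (b), and let $r\in\R$. Every invariant distribution on $V$ supported in $V_{r+}$ agrees on $\cD_{r+}$ with a unique element of $J(\cN)$.}

\bigskip

For $V=\fg$ and large $p$ this is the homogeneity theorem of Waldspurger \cite{W} and DeBacker \cite{D}. They used it to prove, for large $p$, the conjecture of Hales \cite{Ha} and Moy--Prasad \cite{MP} that the local character expansion of a representation of depth $\rho$ is valid on $\fg_{\rho+}$. The hypotheses of \cite{D} involve $\mathfrak{sl}_2$-triples and exponentials of nilpotent elements over the residue field, so they force $p$ to grow with the Coxeter number. To our knowledge the conjecture was open for smaller $p$, apart from special cases such as $\mathrm{GL}_n$. We prove it under the assumptions of (b). Since the exponential series need not converge on $\fg_{0+}$, the statement uses, as in \cite{D}, a mock exponential map $e:\fg_{0+}\to G(F)$. This map is constructed in Sec.\ \ref{exp-sec}.

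\bigskip

\noindent
{\bf Theorem C}. {\it Let $G$ and $p$ be as in (b). Let $\pi$ be an irreducible smooth representation of $G(F)$ of depth $\rho$, with character $\Theta_\pi$. Then the restriction of the distribution $\Theta_\pi\circ e$ to $\fg_{\rho+}$ is a linear combination of Fourier transforms of nilpotent orbital integrals.}

\bigskip

As in \cite{Ho}, \cite{W} and \cite{D}, we use the group action to shrink the support of a test function. The difference is that we first cut the function into pieces localized both at a vector $X\in V$ and at a frequency $\xi\in V^*$, as one does in the theory of wave front sets \cite{He}. We then move each piece by its own group element. A piece can matter only if $X$ is close to the nullcone and $\xi$ is close to the conormal space of its orbit. So we need a cocharacter that contracts $X$ and keeps $\xi$ bounded, and we show that such cocharacters always exist exactly when $V$ is visible (Proposition \ref{contr-prop}). For Theorem B we then compare different values of $r$ by rescaling. This replaces the classification of rational nilpotent orbits used in \cite{D}.

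Theorem A fails for some representations that are not visible (Example \ref{fail-ex}), but we do not know whether it fails for all of them. We prove nothing about Theorems B and C at the primes excluded in (a) and (b).

\bigskip

\noindent
{\it Conventions}. We denote by $O\subset F$ the ring of integers, by $t$ a uniformizer, and by $k$ the residue field. We fix a character $\psi$ of $F$ that is trivial on $tO$ and nontrivial on $O$, and we also regard it as a character of $k$. Given a cocharacter $\la$ of a group acting on a vector space $W$, we write $W^{>0}$, $W^{\ge0}$, etc., for the corresponding sums of weight spaces. In Theorems A and B, ``invariant'' may be read as ``equivariant with respect to a fixed character of $G(F)$ that is trivial on compact subgroups''. The proofs are the same.

\section{Finiteness}

\subsection{Contraction of conormal vectors}

We will use the following results of Kempf \cite[\S3, \S4]{Ke}. Let a reductive group $H$ over a perfect field act linearly on $W$, and let $Z\subset W$ be a closed $H$-stable subvariety. Let $w\notin Z$ be a rational point whose orbit closure meets $Z$. Then there is a rational cocharacter $\la$ with $\lim_{z\to0}\la(z)w\in Z$. Once an invariant length function on cocharacters is fixed, one has over the algebraic closure a canonical set of {\it optimal} such cocharacters. They all define the same parabolic subgroup $P$, and the unipotent radical of $P$ permutes them simply transitively.

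In particular, if $F$ has characteristic zero, then $\cN$ is the set of $F$-points of the nullcone.

In the next proposition the ground field is $\C$. Set
$$\La=\{(x,\xi)\in V\times V^*\ |\ x \text{ lies in the nullcone},\ \lan\xi,\fg x\ran=0\}.$$
This is a closed subvariety, stable under $G$ and under rescaling of each factor.

\begin{prop}\label{contr-prop}
The representation $V$ is visible if and only if the closure of every $G$-orbit in $\La$ meets $\{0\}\times V^*$.
\end{prop}

\begin{proof}
Assume that $V$ is visible. Let $R=\bigoplus R_{ij}$ be the ring $\C[\La]^G$, graded by the degrees in $x$ and in $\xi$. It is enough to show that $R_{ij}=0$ for $i>0$. Indeed, the points $(x,\xi)$ and $(0,\xi)$ of $\La$ then have the same invariants, so their orbit closures meet. Suppose that some $R_{ij}$ with $i>0$ is nonzero.

\medskip

\noindent
{\bf Step 1}. The ring $R$ is reduced and finitely generated, and $R_{i0}=0$ for $i>0$. Among finitely many nonconstant bihomogeneous generators choose $f\in R_{ab}$ with $a/b$ maximal. Then $a,b>0$. The action $\sigma(z)(x,\xi)=(z^{-b}x,z^a\xi)$ multiplies the values of functions in $R_{ij}$ by $z^{aj-bi}$, and $aj-bi\ge0$ whenever $R_{ij}\ne0$. Hence every point of $\operatorname{Spec}R$ has a limit as $z\to0$, and $f$ takes the same value at the limit. So there is a $\sigma$-fixed point at which $f\ne0$. The closed $G$-orbit over this point is $\sigma$-stable.

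\medskip

\noindent
{\bf Step 2}. Fix a maximal compact subgroup $K\subset G$ and a $K$-invariant Hermitian product on $V$, linear in the first variable. Write $y^*=(\cdot,y)\in V^*$. Let $w=(x,y^*)\neq0$ be a vector of minimal length in the closed orbit of Step 1.

By the Kempf--Ness theorem \cite{KN}, the vectors of minimal length form one $K$-orbit. The unit circle $S^1$, acting through $\sigma$, preserves this set. So the stabilizer of $w$ in $K\times S^1$ surjects onto $S^1$. Therefore there are a cocharacter $\gamma$ of $G$ with $\gamma(S^1)\subset K$ and an integer $N>0$ such that $\gamma(z)x=z^{Nb}x$ and $\gamma(z)y^*=z^{-Na}y^*$. Since $\gamma(S^1)$ is unitary, we get $\gamma(z)y=z^{Na}y$. It follows that $\C x+\C y$ lies in the nullcone.

\medskip

\noindent
{\bf Step 3}. Let $A\in\fg$. We have $(Ax,y)=0$ because $w\in\La$. We have $(Ay,x)=0$ because the image of $\fg$ in $\End(V)$ is closed under adjoints. We have $(Ax,x)=(Ay,y)$ because $w$ has minimal length. So for all $\alpha,\beta\in\C$,
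$$\lan\alpha y^*-\beta x^*,A(\alpha x+\beta y)\ran=\alpha^2(Ax,y)+\alpha\beta\bigl((Ay,y)-(Ax,x)\bigr)-\beta^2(Ay,x)=0.$$
Together with Step 2, this shows that $\La$ contains the plane spanned by $(x,y^*)$ and $(y,-x^*)$. The symplectic pairing of these two vectors is $\pm(\|x\|^2+\|y\|^2)\ne0$. On the other hand, $\La$ is a finite union of conormal bundles of orbits. A dense open subset of the plane lies in one of them, so the plane is isotropic. This contradiction proves the first implication.

\medskip

For the converse, let $\La_\la=\La\cap(V^{>0}\times(V^*)^{\ge0})$ for a cocharacter $\la$. By Kempf's theorem, $\La$ is a finite union of sets $G\cdot\La_\la$. The subspace $V^{>0}\times(V^*)^{\ge0}$ is Lagrangian and the moment map vanishes on $\La_\la$, so each $G\cdot\La_\la$ is isotropic. Hence $\dim\La\le\dim V$. But the conormal bundles of a positive-dimensional family of orbits in the nullcone would sweep out a subset of $\La$ of larger dimension.
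\end{proof}

The plane in Step 3 is the quaternionic line through $w$, familiar from hyperk\"ahler reduction \cite{HKLR}. For polar representations, related questions on the zero fiber of the moment map are studied in \cite{BLLT}.

\subsection{The proof of finiteness}

\begin{proof}[Proof of Theorem A]
{\bf Step 1}. We first choose a convenient lattice. Let $S$ be a maximal split torus. Let $\mathcal G$ be the parahoric group scheme of a special vertex in the apartment of $S$, and let $K=\mathcal G(O)$. Then $\mathcal G$ contains a split torus extending $S$, and $G(F)=K\cdot P(F)$ for every parabolic $F$-subgroup $P$ (see \cite{KaP}). By \cite{Se}, $V$ contains a $\mathcal G$-stable lattice $L$. This lattice is $K$-stable and is the sum of its intersections with the weight spaces of $S$. The same is true of
$$L^\perp=\{\xi\in V^*\ |\ \psi(\lan\xi,L\ran)=1\}.$$
Every lattice contains a multiple of $L$, so it suffices to prove finiteness for lattices of this kind.

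\medskip

\noindent
{\bf Step 2}. Let $Q=(L\setminus tL)\times L^\perp$ and $\Sigma=Q\cap\La(F)$. Both sets are compact. For $h\in G(F)$ let $U_h\subset Q$ be the compact open set of pairs that $h$ maps into $tL\times L^\perp$. We claim that the sets $U_h$ cover $\Sigma$.

Let $(v,\xi)\in\Sigma$. Proposition \ref{contr-prop} applies over $\overline F\simeq\C$. Together with Kempf's theorem it gives an $F$-cocharacter $\la$ with $v\in V^{>0}$ and $\xi\in(V^*)^{\ge0}$. These conditions do not change if $\la$ is conjugated by its parabolic subgroup. By the Iwasawa decomposition we may thus assume that $\la$ is $K$-conjugate to a cocharacter of $S$. Then $L$ and $L^\perp$ are graded by $\la$, and $(v,\xi)\in U_{\la(t)}$. This proves the claim. Fix a finite set $H\subset G(F)$ such that the $U_h$ with $h\in H$ cover $\Sigma$.

Let $P_1,\ldots,P_l$ be homogeneous generators of positive degree of the ring of invariants. Choose a lattice $\fk\subset\fg$ so small that $\exp$ maps $\fk$ into $K$, that $\fk L\subset L$, and that $(\exp A-1-A)L\subset t^{2i}L$ for $A\in t^i\fk$ and $i\ge0$. The compact sets
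$$\Sigma_m=\{(v,\xi)\in Q\ |\ P_j(v)\in t^mO \text{ for all } j,\ \ \psi(\lan\xi,t^{-m}\fk v\ran)=1\}$$
decrease to $\Sigma$. So we can fix $m\ge1$ such that $\Sigma_m\subset\bigcup_{h\in H}U_h$ and each of these $U_h$ is a union of cosets of $t^mL\times t^mL^\perp$. Then fix $n_0\ge2m$ with $P_j(t^{n_0}\Omega)\subset t^mO$ for all $j$.

\medskip

\noindent
{\bf Step 3}. Let $T\in J(\Omega)$ vanish on $C(t^{1-n}L/L)$, where $n>n_0$. We claim that $T$ vanishes on $C(t^{-n}L/L)$. It is enough to consider a function $f$ supported on one coset $X+t^{-m}L$, with $v:=t^nX\in L\setminus tL$, and satisfying
$$f(Y+u)=\psi(\lan\xi,u\ran)f(Y),\qquad u\in t^{-m}L,$$
for some $\xi\in L^\perp$. Suppose that $T(f)\ne0$. Then we can choose $X\in\Omega$.

For $A\in t^{n-m}\fk$ and $Y$ in our coset, we have $\exp(A)Y\equiv Y+AX$ modulo $L$, and $AX\in t^{-m}L$. Hence $f\circ\exp(A)=\psi(\lan\xi,AX\ran)f$. Since $T$ is invariant, the factor must be $1$. So $(v,\xi)\in\Sigma_m$, and $(v,\xi)\in U_h$ for some $h\in H$.

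The function $f\circ h^{-1}$ is supported on $t^{-n}h(v+t^{n-m}L)\subset t^{1-n}L$. Its frequencies lie in $h(\xi+t^mL^\perp)\subset L^\perp$, so it is $L$-invariant. Thus $T(f\circ h^{-1})=0$, which contradicts $T(f)\neq0$.

By induction on $n$, the restriction of $T\in J(\Omega)$ to $C_c(V/L)$ is determined by its restriction to the finite-dimensional space $C(t^{-n_0}L/L)$.

\medskip

\noindent
{\bf Step 4}. For the last assertion let $\Omega_0$ be the set where all $P_j$ are integral, and let $M_n$ be the image of $C_c(V/L)$ in the coinvariants of $C_c^\infty(t^n\Omega_0)$. The dual of $M_n$ is the restriction of $J(t^n\Omega_0)$ to $C_c(V/L)$. So $M_n$ is finite-dimensional, and the surjections $M_n\to M_{n+1}$ are eventually bijective. Since $\bigcap_nt^n\Omega_0=\cN$, their colimit is the image of $C_c(V/L)$ in the coinvariants of $C_c^\infty(\cN)$. Hence $J(t^n\Omega_0)$ and $J(\cN)$ have the same restriction to $C_c(V/L)$ for large $n$. As $\Omega$ lies in a multiple of $\Omega_0$, the assertion follows by rescaling.
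\end{proof}

\begin{example}\label{fail-ex}
Let $G=\mathrm{SL}_2$ and $V=F^2\oplus F^2$. The distributions $f\mapsto\int_{F^2}f(u,cu)\,du$, for $c\in F$, are linearly independent elements of $J(\cN)$. They are all homogeneous of the same degree, so they remain independent on $C_c(V/L)$. Thus Theorem A fails for this representation.
\end{example}

\section{Homogeneity}

\subsection{Moy--Prasad lattices}\label{MP-sec}

In this section we are in one of the settings (a), (b). Let $\cB$ be the extended building of $G(F)$, and let $\cA$ be the apartment of a maximal split torus $S$. Let $V=\bigoplus V^\alpha$ be the weight decomposition under $S$.

In setting (a) we identify $\cA$ with $X_*(S)\otimes\R$ and put
$$V_{x,r}=\bigoplus_\alpha t^{\lceil r-\lan\alpha,x\ran\rceil}V^\alpha(O),\qquad V_{gx,r}=gV_{x,r}\qquad(x\in\cA,\ g\in G(F)).$$
In setting (b) the group $G$ splits over a tamely ramified Galois extension $E$, and $\fg_{x,r}=\fg\cap\fg(E)_{x,r}$, where the valuation of $E$ extends that of $F$. In both settings $V_{x,r+}=\bigcup_{s>r}V_{x,s}$ and $\sV_{x,r}=V_{x,r}/V_{x,r+}$. We write $\sg_{x,r}$ for this quotient when $V=\fg$. Let $G_{x,a}$ be the Moy--Prasad subgroups, and let $\sG_x$ be the connected reductive $k$-group with $\sG_x(k)=G_{x,0}/G_{x,0+}$.

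We need the following standard facts (see \cite{MP}, \cite[\S1]{Ad}, \cite{KaP}). In setting (a) they follow at once from the displayed formula.

\begin{itemize}
\item[(P1)] The filtration $V_{x,\bullet}$ is left continuous, its jumps are discrete, and $V_{x,r+1}=tV_{x,r}$. For $x,y\in\cA$ one has $V_{y,r}=\bigoplus_\alpha V^\alpha\cap V_{x,r-\lan\alpha,y-x\ran}$.
\item[(P2)] The action of $G_{x,0}$ on $\sV_{x,r}$ comes from an algebraic representation of $\sG_x$. For $x\in\cA$ the torus $S$ reduces to a maximal split torus of $\sG_x$, compatibly with the weight decompositions.
\item[(P3)] The action of $\fg$ induces $k$-bilinear maps $\sg_{x,a}\times\sV_{x,s}\to\sV_{x,s+a}$. For $a>0$ and $A\in\sg_{x,a}$ there is $g\in G_{x,a}$ such that $g-1$ maps $V_{x,s}$ to $V_{x,s+a}$ and induces $A$ on the quotients, for all $s$.
\end{itemize}

We call $X\in\sV_{x,s}\otimes\bar k$ {\it unstable} if $0$ lies in the closure of its $\sG_x$-orbit. We often regard an element of $\sV_{x,s}$ as a coset in $V$.

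\begin{lemma}\label{lattice-lem}
(i) Let $\la$ be a $k$-cocharacter of $\sG_x$, and let $r,s\in\R$. There is $y\in\cB$ such that, for $u\in\{r,s\}$, the lattices $V_{y,u}$ and $V_{y,u+}$ are the preimages in $V_{x,u}$ of $\sV_{x,u}^{\ge0}$ and $\sV_{x,u}^{>0}$.

\noindent
(ii) Let $(x_n)$ be a sequence in $\cB$. After moving each $x_n$ by an element of $G(F)$ and passing to a subsequence, we can find $x\in\cB$ such that, for every convergent sequence $u_n\to u$,
$$V_{x,u+}\subset V_{x_n,u_n+}\subset V_{x_n,u_n}\subset V_{x,u}\qquad\text{for large } n.$$
For fixed $r$, the pairs $(V_{x,r},V_{x,r+})$ fall into finitely many $G(F)$-orbits.

\noindent
(iii) If a coset $X\in\sV_{x,s}$ is unstable, it is contained in $V_{s+}$. Otherwise it is disjoint from $V_{s+}$.

\noindent
(iv) The complement of $\cN$ is the union of the cosets $X\in\sV_{x,s}$ that are not unstable, over all $x$ and $s$.
\end{lemma}

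\begin{proof}
(i) After conjugating by $G(F)$ we may assume that $x\in\cA$ and that $\la$ comes from a cocharacter of $S$. By (P1) we can take $y=x+\epsilon\la$ with $\epsilon>0$ small.

\noindent
(ii) Every point of $\cB$ is conjugate to a point in a fixed compact subset of $\cA$. Both assertions then follow from (P1).

\noindent
(iii) If $X$ is unstable, Kempf's theorem and (i) give $y$ with $X\subset V_{y,s+}$. Conversely, suppose that $X$ meets $V_{y,s+}$. We may assume that $x,y\in\cA$. By (P1), every weight $\alpha$ occurring in $X$ satisfies $\lan\alpha,y-x\ran>0$, so $X$ is unstable.

\noindent
(iv) The compactness used in (ii) shows that $\cN=\bigcap_sV_s$. So by (iii) the cosets in question are disjoint from $\cN$. If $Y\notin\cN$, then by (ii) there is a largest $s$ with $Y\in V_s$. Choose $x$ with $Y\in V_{x,s}$. By (iii) the coset of $Y$ in $\sV_{x,s}$ is not unstable.
\end{proof}

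Apart from (P1)--(P3), the only input to the proof of Theorem B is the following statement over the residue field. It is proved in Appendix \ref{app-sec}.

\begin{prop}\label{residue-prop}
Let $x\in\cB$ and $r,s\in\R$, and let $X\in\sV_{x,s}\otimes\bar k$ be unstable.

\noindent
(i) The $\sG_x$-orbit of $X$ is stable under nonzero scalars.

\noindent
(ii) Let $\xi\in\sV_{x,r}^*\otimes\bar k$ satisfy $\lan\xi,\sg_{x,r-s}X\ran=0$. Then the closure of the $\sG_x$-orbit of $(X,\xi)$ meets $\{0\}\times\sV^*_{x,r}$.
\end{prop}

The application to characters requires a support condition weaker than the one in Theorem B. The following is a variant of the condition used in \cite{D}.

\begin{definition}\label{J-def}
Let $\cJ_r$ be the space of invariant linear functionals $T$ on $\cD_{r+}$ with the following property. If $s\le r$ and $f\in C(V_{x,s}/V_{x,r+})$ is supported on a coset $X\in\sV_{x,s}$ that is not unstable, then $T(f)=0$.
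\end{definition}

For $r'<r$ we have $\cD_{r'+}\subset\cD_r\subset\cD_{r+}$, and restriction maps $\cJ_r$ to $\cJ_{r'}$. By Lemma \ref{lattice-lem}(iii), an invariant distribution supported in $V_{r+}$ restricts to an element of $\cJ_r$. So Theorem B follows from the next result.

\begin{theorem}\label{hom-thm}
For every $r\in\R$, restriction is an isomorphism $J(\cN)\to\cJ_r$.
\end{theorem}

\subsection{Shrinking the support}

\begin{lemma}\label{support-lem}
If $T\in\cJ_r$ vanishes on $C(V_{x,r}/V_{x,r+})$ for all $x$, then $T=0$. In particular, $\cJ_r$ is finite-dimensional.
\end{lemma}

\begin{proof}
Suppose that $T\ne0$. Consider the numbers $s\le r$ such that $T$ is nonzero on $C(V_{x,s}/V_{x,r+})$ for some $x$. By Lemma \ref{lattice-lem}(ii) there is a largest one. Fix this $s$ and a corresponding $x$. By assumption $s<r$, so $V_{x,r}\subset V_{x,s+}$. Hence we can find $f$ with $T(f)\ne0$ that is supported on one coset $X\in\sV_{x,s}$ and satisfies
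$$f(Y+u)=\psi(\lan\xi,u\ran)f(Y),\qquad u\in V_{x,r},$$
for some $\xi\in\sV_{x,r}^*$. By the definition of $\cJ_r$, the coset $X$ is unstable.

Let $A\in\sg_{x,r-s}$, and let $g$ be as in (P3). Then $f\circ g=\psi(\lan\xi,AX\ran)f$. Since $T$ is invariant, the factor is $1$ for all $A$, so $\lan\xi,\sg_{x,r-s}X\ran=0$. By Proposition \ref{residue-prop}(ii) and Kempf's theorem, there is a $k$-cocharacter of $\sG_x$ such that $X\in\sV_{x,s}^{>0}$ and $\xi$ has nonnegative weights. The latter condition says that $\xi$ vanishes on $\sV_{x,r}^{>0}$.

Let $y$ be given by Lemma \ref{lattice-lem}(i). Then $f$ is supported on $V_{y,s+}$ and is invariant under $V_{y,r+}$. This contradicts the maximality of $s$.

Finite-dimensionality follows from the last assertion of Lemma \ref{lattice-lem}(ii).
\end{proof}

\subsection{Changing the level}

We begin with a rationality statement that needs no assumption on $p$.

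\begin{lemma}\label{Lang-lem}
Let $H$ be a connected linear algebraic group over $k$ acting linearly on $W$. Let $X,Y\in W(k)$ lie in one geometric orbit. Suppose that a $k$-cocharacter $\la$ satisfies $\la(z)X=z^dX$ and $\lim_{z\to0}z^d\la(z)^{-1}Y=X$. Then $Y\in H(k)X$.
\end{lemma}

\begin{proof}
Let $C$ be the reduced stabilizer of $X$. The orbit map $q:H/C^\circ\to HX$ is finite, and its fibers over $\bar k$-points are torsors under $C/C^\circ$. Let $\Gm$ act on $H/C^\circ$ by $h\mapsto\la(z)^{-1}h\la(z)$. This lifts the action $z^d\la(z)^{-1}$ on the orbit. It commutes with $C/C^\circ$ because $\Gm$ is connected.

Since $q$ is finite, each point of $q^{-1}(Y)$ has a limit in $q^{-1}(X)$ as $z\to0$. The limit map is a map of torsors, so it is a bijection, and it commutes with Frobenius. The point whose limit is the identity coset is therefore rational. By Lang's theorem for $C^\circ$, it lifts to $H(k)$.
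\end{proof}

The next proof uses the positivity argument known from generalized Gelfand--Graev characters (see \cite{BM}, \cite{D}), with Lemma \ref{Lang-lem} in place of $\mathfrak{sl}_2$-theory.

\begin{lemma}\label{level-lem}
If $T\in\cJ_r$ vanishes on $\cD_r$, then $T=0$.
\end{lemma}

\begin{proof}
Fix $x$. For $X\in\sV_{x,r}$ let $\tau(X)$ be the value of $T$ on the characteristic function of the coset $X$. The function $\tau$ is $\sG_x(k)$-invariant and is supported on unstable elements. By Lemma \ref{support-lem} it suffices to show that $\tau=0$.

Let $\la$ be a $k$-cocharacter of $\sG_x$. By Lemma \ref{lattice-lem}(i), applied to $\la^{-1}$, the preimage of $\sV_{x,r}^{\le0}$ is of the form $V_{y,r}$. Since $T$ vanishes on $\cD_r$, we get
\begin{equation}\label{slice-eq}
\sum_{Y\in X+\sV_{x,r}^{\le0}}\tau(Y)=0\qquad\text{for all } X\in\sV_{x,r}.
\end{equation}

Suppose that $\tau\ne0$. Taking $\la$ trivial, we see that $\tau$ is not supported at $0$. Among the nonzero points of its support choose $X$ with geometric orbit of maximal dimension. By Proposition \ref{residue-prop}(i), a maximal $k$-torus of the reduced stabilizer of the line through $X$ acts nontrivially on this line. Choose a cocharacter of this torus having positive weight on $X$, and add up its Galois conjugates. We obtain a $k$-cocharacter $\la$ with $\la(z)X=z^dX$ and $d>0$.

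Consider \eqref{slice-eq} for this $\la$, and let $Y$ be a term with $\tau(Y)\ne0$. We have $\lim_{z\to0}z^d\la(z)^{-1}Y=X$. The orbit of $Y$ is stable under scalars, so its closure contains $X$. By maximality of the dimension, $X$ and $Y$ lie in one geometric orbit. By Lemma \ref{Lang-lem} they are conjugate under $\sG_x(k)$. Thus the sum \eqref{slice-eq} is a positive integer multiple of $\tau(X)\ne0$, a contradiction.
\end{proof}

\subsection{The proof of homogeneity}

\begin{proof}[Proof of Theorem \ref{hom-thm}]
We first show that $\cJ_r\to\cJ_{r'}$ is injective for $r'<r$. Suppose that $T\ne0$ lies in the kernel. Let $u\ge r'$ be the infimum of the numbers $u'\le r$ such that $T$ is nonzero on $\cD_{u'+}$. By Lemma \ref{lattice-lem}(ii), $T$ is nonzero on $\cD_{u+}$. On the other hand, it vanishes on $\cD_u=\bigcup_{u'<u}\cD_{u'+}$. This contradicts Lemma \ref{level-lem}, applied to the image of $T$ in $\cJ_u$.

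Multiplication by $t$ on $V$ identifies $\cJ_r$ with $\cJ_{r+1}$, and these spaces are finite-dimensional by Lemma \ref{support-lem}. So the injective restriction map $\cJ_{r+1}\to\cJ_r$ is bijective. Hence
$$\varprojlim_n\cJ_{r+n}\longrightarrow\cJ_r$$
is an isomorphism. The union of the spaces $\cD_{(r+n)+}$ is $C_c^\infty(V)$. So the left side is the space of invariant distributions that vanish on every coset $X\in\sV_{x,s}$ that is not unstable. By Lemma \ref{lattice-lem}(iv) this space is $J(\cN)$.
\end{proof}

\section{The local character expansion}

\subsection{The mock exponential}\label{exp-sec}

From now on we are in setting (b). Let $\widetilde G$ be the simply connected cover of $G$. Since $p$ is very good, its Lie algebra is $\fg$. We use the projection of Bardsley and Richardson \cite{BR}, which serves a similar purpose in \cite{BKV}.

For a classical type, let $W$ be the sum of the distinct Galois conjugates of the natural representation of $\widetilde G_E$. For an exceptional type, let $W$ be the adjoint representation. Let $\kappa$ be the trace form of $W$ on $\fg$. In very good characteristic the trace forms of the natural representations, and the Killing forms of exceptional types, are nondegenerate (see \cite[I.5]{SS}). The number of Galois conjugates is prime to $p$. So $\kappa$ is perfect on the Chevalley lattice over the ring of integers $O_E$, and the orthogonal projection $\pr:\End(W)\to\fg$ is defined over $O_E$. Put
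$$\varphi:\widetilde G\to\fg,\qquad\varphi(g)=\pr(g-1).$$
The isomorphism class of $W$ is Galois stable, so $\kappa$ and $\varphi$ are defined over $F$. The map $\varphi$ is equivariant for conjugation by $G$.

The annihilator of $\fg_{x,r}$ with respect to $\psi\circ\kappa$ is $\fg_{x,(-r)+}$. Over $E$ the corresponding duality is clear from the formula for the lattices. It descends to $F$ by taking traces, because $E/F$ is tame.

\begin{lemma}\label{exp-lem}
(i) For $a,b>0$, $g\in\widetilde G_{x,a}$ and $h\in\widetilde G_{x,b}$, one has $\varphi(hg)\equiv\varphi(h)+\varphi(g)$ modulo $\fg_{x,a+b}$.

\noindent
(ii) For $a>0$, the map $\varphi$ is a bijection $\widetilde G_{x,a}\to\fg_{x,a}$ that takes a Haar measure to a Haar measure.

\noindent
(iii) The inverses of these bijections glue to a $G(F)$-equivariant map $\fg_{0+}\to\widetilde G(F)$.
\end{lemma}

\begin{proof}
We work over $E$ first. We have $g-1\in\End(W)_{x,a}$, and $\pr$ respects the filtrations. So (i) follows from the identity $hg-1=(h-1)+(g-1)+(h-1)(g-1)$. Checking on root subgroups and on the torus, we see that $\varphi$ induces the Moy--Prasad isomorphism $\widetilde G_{x,b}/\widetilde G_{x,b+}\to\sg_{x,b}$ for every $b>0$. By successive approximation, $\varphi$ is bijective on $\widetilde G_{x,a}$, and for $b\geq a$ it takes cosets of $\widetilde G_{x,b}$ onto cosets of $\fg_{x,b}$. Passing to Galois invariants we get (i) and (ii) over $F$.

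For (iii), let $Z\in\fg_{x,0+}\cap\fg_{y,0+}$. By (P1), $Z\in\fg_{z,0+}$ for every $z$ in the segment $[x,y]$. Let $g_z$ be the preimage of $Z$ in $\widetilde G_{z,0+}$. For $z'$ close to $z$ we have $\widetilde G_{z,0+}\subset\widetilde G_{z',0+}$, so $g_{z'}=g_z$. Hence $g_x=g_y$.
\end{proof}

Let $e:\fg_{0+}\to G(F)$ be the composition of the map in (iii) with the covering map. For an admissible representation $\pi$ of $G(F)$, we denote by $\Theta_\pi\circ e$ the invariant distribution
$$\phi\mapsto\operatorname{tr}\int\phi(Z)\pi(e(Z))\,dZ,\qquad\phi\in C_c^\infty(\fg_{0+}).$$

\subsection{The range of validity}

The passage from homogeneity to characters follows \cite{W} and \cite{D}.

\begin{proof}[Proof of Theorem C]
Let $\widehat f(Z)=\int f(Y)\psi(\kappa(Y,Z))\,dY$. A function $f$ is invariant under $\fg_{x,r+}$ if and only if $\widehat f$ is supported on $\fg_{x,-r}$. So for $r<-\rho$ we can define an invariant functional on $\cD_{r+}$ by
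$$T(f)=(\Theta_\pi\circ e)(\widehat f).$$
We claim that $T\in\cJ_r$.

Let $s\le r$, and let $f\in C(\fg_{x,s}/\fg_{x,r+})$ be supported on $X+\fg_{x,s+}$, with $T(f)\ne0$. Put $b=-s$. For $Z'\in\fg_{x,b}$ we have $\widehat f(Z+Z')=\psi(\kappa(X,Z'))\widehat f(Z)$. By Lemma \ref{exp-lem}(i), the formula $\eta(h)=\psi(\kappa(X,\varphi(h)))$ defines a character of $\widetilde G_{x,b}$, and
$$\widehat f(\varphi(hg))=\eta(h)\widehat f(\varphi(g))\qquad\text{for } h\in\widetilde G_{x,b},\ g\in\widetilde G_{x,-r}.$$
By Lemma \ref{exp-lem}(ii), the image of the nonzero operator $\int\widehat f(Z)\pi(e(Z))\,dZ$ therefore consists of vectors on which $\widetilde G_{x,b}$ acts by $\eta^{-1}$.

Since $\pi$ is irreducible of depth $\rho$, it is spanned by vectors fixed under the groups $G_{y,\rho+}$, $y\in\cB$. One of these vectors has a nonzero $\eta^{-1}$-component. For the corresponding $y$, the character $\eta$ is trivial on $\widetilde G_{x,b}\cap\widetilde G_{y,\rho+}$. By Lemma \ref{exp-lem}(iii), $\varphi$ maps this group onto $\fg_{x,b}\cap\fg_{y,\rho+}$. Taking annihilators, we get
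$$X\in\fg_{x,s+}+\fg_{y,-\rho}.$$
As $-\rho>s$, the coset $X+\fg_{x,s+}$ meets $\fg_{s+}$. So it is unstable by Lemma \ref{lattice-lem}(iii), which proves the claim.

By Theorem \ref{hom-thm}, $T$ agrees on $\cD_{r+}$ with a unique $T_0\in J(\cN)$. By uniqueness, $T_0$ does not depend on $r<-\rho$. The Fourier transforms of the spaces $\cD_{r+}$ with $r<-\rho$ exhaust $C_c^\infty(\fg_{\rho+})$. So on $\fg_{\rho+}$ the distribution $\Theta_\pi\circ e$ is the inverse Fourier transform of $T_0$.

Finally, there are finitely many nilpotent $G(F)$-orbits in $\fg$, and their orbital integrals converge. See \cite{R} in characteristic zero and \cite{M} in very good positive characteristic. Hence $T_0$ is a linear combination of these integrals.
\end{proof}

\appendix

\section{Contraction over the residue field}\label{app-sec}

Here we prove Proposition \ref{residue-prop}. We may assume that $X\ne0$.

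\subsection{Gradings}

Let $G$ be split and let $x\in\cA$. Let $D\subset S$ be the diagonalizable subgroup scheme whose character group is the image of the map $X^*(S)\to\R/\Z$, $\alpha\mapsto\lan\alpha,x\ran$. Over $k$ it need not be smooth. Dividing by powers of $t$, we identify $\sV_{x,s}$ with the $D$-eigenspace
$$\bigoplus_{\lan\alpha,x\ran\equiv s\bmod\Z}V^\alpha(k),$$
and similarly for $\fg$. The group $\sG_x$ becomes the identity component of the centralizer of $D$, and all actions are the restrictions of those of $G$ and $\fg$.

Extend $\xi$ by zero on the other eigenspaces. Then $X$ lies in the nullcone of $V$, and both $X$ and $\xi$ are $D$-eigenvectors. Comparing degrees, we see that the hypothesis of Proposition \ref{residue-prop}(ii) is equivalent to $\lan\xi,\fg X\ran=0$.

\subsection{Visible representations}

Assume (a). The group and the eigenspaces just described are determined by sets of roots and weights. So as $x$, $r$ and $s$ vary, only finitely many configurations occur, each defined over $\Z$.

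For a fixed configuration, the two assertions of Proposition \ref{residue-prop} are first order statements about the algebraically closed field. Indeed, by Kempf's theorem the conditions on orbit closures can be tested on conjugates of finitely many cocharacters of $S$, one for each pattern of signs of the weights. By the Lefschetz principle it is enough to prove the assertions over $\C$. They then hold for all sufficiently large $p$, and this defines the constant in (a).

For (i), note that the connected group of scalars fixes each of the finitely many $G$-orbits in the nullcone. So $X\in\fg X$. Comparing degrees gives $X\in\operatorname{Lie}(\sG_x)X$. Hence the $\sG_x$-orbits inside the irreducible variety $(\sG_x\times\Gm)X$ are open, and there is only one.

For (ii), Proposition \ref{contr-prop} shows that the closure of the $G$-orbit of $(X,\xi)$ meets $\{0\}\times V^*$. Let $P\subset G$ be the parabolic subgroup of the optimal cocharacters. The optimal cocharacters do not change when $X$ and $\xi$ are rescaled, so $D$ normalizes $P$. Thus $D$ is a diagonalizable subgroup of $P$, and it lies in a Levi subgroup. That Levi subgroup is the centralizer of an optimal cocharacter. This cocharacter commutes with $D$, so it lies in $\sG_x$, as required.

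\subsection{Adjoint representations of split groups}

Assume (b), with $G$ split, and work over $\bar k$. Identify $\fg^*$ with $\fg$ by a nondegenerate invariant form. Then $X$ is nilpotent, and the hypothesis on $\xi$ says that $[X,\xi]=0$.

We use the following facts, valid in very good characteristic (see \cite[\S2, \S5]{J}, \cite{P}). The scheme-theoretic centralizer $G_X$ is smooth. There is a cocharacter $\la$ such that $\la(z)X=z^2X$ and such that $G_X$ lies in the parabolic subgroup $P(\la)$. In particular, the centralizer of $X$ in $\fg$ lies in $\fg^{\ge0}$. Both assertions of Proposition \ref{residue-prop} follow if $\la$ can be chosen to commute with $D$.

Let $N$ be the scheme-theoretic stabilizer of the line through $X$. It contains $D$. It is an extension of $\Gm$ by $G_X$, so it is smooth, and $N=G_X\cdot\la(\Gm)\subset P(\la)$. By \cite[Prop.\ 2.1.8]{CGP} we have $N=Z\ltimes U$, where $Z$ is the centralizer of $\la$ in $N$ and $U$ is smooth, connected and unipotent.

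Let $D'\subset Z$ be the image of $D$. Since $D\cap U$ is trivial, $D$ and $D'$ are two complements to $U$ in $D'\ltimes U$. Over an algebraically closed field, any two splittings of an extension of a diagonalizable group scheme by a smooth unipotent group $U$ are conjugate by a point of $U$ \cite[XVII, Thm.\ 5.1.1]{SGA}. So a $U(\bar k)$-conjugate of $\la$ commutes with $D$. Conjugation by $N$ preserves the two properties of $\la$, so we are done.

\subsection{Tame descent}

Assume (b) in general. Let $I$ be the inertia group of $E/F$, which is cyclic of order prime to $p$. We mark the objects attached to $G_E$ by a superscript $E$. Over $\bar k$, the group $I$ acts compatibly on $\sG_x^E$ and on the spaces $\sg^E_{x,s}$. One has $\sg_{x,s}=(\sg^E_{x,s})^I$, and $\sG_x$ is the identity component of $(\sG_x^E)^I$ (see \cite[\S4]{RY}, \cite{KaP}). The proposition is already proved for $G_E$.

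For (i), let $N$ be the identity component of the reduced stabilizer in $\sG^E_x$ of the line through $X$. It acts on this line by a nontrivial $I$-invariant character. A generator of $I$ acts on $N$ by a semisimple automorphism, so it preserves a maximal torus \cite[Thm.\ 7.5]{St}. Take a cocharacter of this torus with positive weight on $X$, and add up its $I$-conjugates. The result is a cocharacter of $\sG_x$ with positive weight on $X$.

For (ii), extend $\xi$ to an $I$-invariant functional on $\sg^E_{x,r}$. Averaging over $I$ shows that it vanishes on $\sg^E_{x,r-s}X$. So the closure of the $\sG_x^E$-orbit of $(X,\xi)$ meets the subspace where the first component is zero. Choose an $I$-invariant length function. Then $I$ acts on the set of optimal cocharacters, which is a torsor under the $\bar k$-points of a unipotent group. This group is nilpotent of $p$-power exponent and $|I|$ is prime to $p$, so the torsor has an $I$-fixed point. This point is a cocharacter of $\sG_x$ that contracts $X$ and keeps $\xi$ bounded. \qed

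\end{document}
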